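# The inverse σ_k-flow converges without any stability hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any compact Kähler manifold, for any pair of Kähler classes and any $k<n$, the inverse $\sigma_k$-flow converges to a canonical closed positive current. The convergence is smooth outside a proper analytic set. The limit solves the inverse $\sigma_k$ equation with constant equal to the birational minimal slope. We deduce an unconditional form of Xiao's positivity theorem for $(n-1,n-1)$-classes.

## 1. Introduction

Let $(X,\chi)$ be a connected compact Kähler manifold of dimension $n\ge2$, let $\alpha$ be a Kähler class, and write $dd^c=i\partial\bar\partial$. For a positive $(1,1)$-form $A$, let $\mu_1\ge\dots\ge\mu_n$ be the reciprocals of its eigenvalues with respect to $\chi$. Fix constants $c_1,\dots,c_n\ge0$ with $c_k>0$ for some $k<n$, and put
$$F(A)=\sum_j c_j\sigma_j(\mu),\qquad \Lambda(A)=\sum_j c_j\binom nj\chi^j\wedge A^{n-j}=F(A)A^n .$$
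Set $F(A)=+\infty$ if $A$ is not positive definite.

The generalized Monge–Ampère equation for $\omega\in\alpha$ is $F(\omega)=c$, where $c=\Lambda(\alpha)/\alpha^n$. The case $F=\sigma_k$ is the inverse $\sigma_k$ equation, and $F=\sigma_1$ is the $J$-equation. For an irreducible subvariety $V$ of dimension $0<p<n$, put
$$J(V)=\int_V\Big(c\,\alpha^p-\sum_{j\le p}c_j\binom pj\chi^j\alpha^{p-j}\Big).$$
We call $\alpha$ *stable* if all $J(V)>0$, *semistable* if all $J(V)\ge0$, and *unstable* otherwise.

Given a Kähler form $\omega_0\in\alpha$, consider the flow
$$\partial_t\varphi_t=-h(F(\omega_t)),\qquad \omega_t=\omega_0+dd^c\varphi_t,\qquad\varphi_0=0. \tag{1}$$
Here $h$ is smooth on $(0,\infty)$, $h'>0$, and $x\mapsto h(e^x)$ is convex. Adding a constant to $h$ does not change $\omega_t$. The inverse $\sigma_k$-flow of Fang–Lai–Ma [FLM] is the case $F=\sigma_k$, $h(x)=x^{1/k}$.

### Previously known results

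* **Stable classes.** Xiao [X] assumed $\alpha^n\ge n\alpha\chi^{n-1}$ and $(\alpha^{n-1}-\chi^{n-1})\cdot E>0$ for all prime divisors $E$. He proved that $\alpha^{n-1}-\chi^{n-1}$ is then interior to the dual of the pseudoeffective cone. This is a weak form of the Lejmi–Székelyhidi conjecture [LS]. After work of G. Chen [C], Datar–Pingali [DP] and Song [So], Fang–Ma [FM] proved the full statement: *$F(\omega)=c$ has a Kähler solution in $\alpha$ if and only if $\alpha$ is stable.*
* **Semistable classes.** Murakami [M] constructed weak solutions and proved weak convergence of the associated flow. Fu–Li–Zhang–Zhang [FLZZ] proved regularity off the null locus for a large family of semistable equations with positive polynomial mass.
* **Unstable classes, $F=\sigma_1$.** Datar–Mete–Song [DMS] introduced the minimal slope and conjectured that there is a canonical singular solution. Fu [F] characterized semistability by the minimal slope. Liu [L] proved existence, uniqueness and partial regularity of the singular solution, and convergence of the $J$-flow.
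* **Unstable classes, $k\ge2$.** To my knowledge, convergence was known only in symmetric examples, under the Calabi ansatz (Fang–Lai [FL]).

### New results

We treat every $F$ and every $\alpha$. Write $S_{ac}$ for the absolutely continuous part of a current $S$, and define
$$\zeta=\inf\{\operatorname{ess\,sup}F(S_{ac}) : S\in\alpha\text{ a closed positive current}\}.$$

**Theorem A.**

1. There is exactly one closed positive current $T\in\alpha$ with $F(T_{ac})\le\zeta$ almost everywhere.
2. There is a proper analytic set $Z\subset X$ such that, on $X\setminus Z$, the current $T$ is a smooth Kähler form with $F(T)=\zeta$.
3. For every $\omega_0$ and $h$, the flow (1) exists for all time, and $\omega_t\to T$ weakly on $X$ and in $C^\infty_{loc}(X\setminus Z)$. Moreover $C^{-1}d^N\chi\le\omega_t\le Cd^{-N}\chi$ uniformly in $t$, for some $C,N$, where $d=\min(1,\operatorname{dist}(\cdot,Z))$.

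An *admissible class* is a nef class $P=\pi^*\alpha-\{D\}$ with $P^n>0$. Here $\pi:Y\to X$ is a composition of blow-ups with smooth centres and $D$ is an effective $\mathbb R$-divisor. On $Y$ we define $\Lambda$ using $\pi^*\chi$.

**Theorem B.**

1. $\zeta=\inf\{\Lambda(P)/P^n: P\text{ admissible}\}$.
2. $\alpha$ is stable if and only if $T$ is a smooth Kähler form on $X$.
3. $\alpha$ is semistable $\iff\zeta=c\iff$ all Lelong numbers of $T$ vanish.

On $X\setminus Z$ put
$$\Omega_T=\zeta T^{n-1}-\sum_{j<n}c_j\binom{n-1}j\chi^j\wedge T^{n-1-j}.$$
Let $D_T$ be the effective divisor with $[D_T]=\mathbf 1_ZT$.

**Theorem C.** The form $\Omega_T$ is strictly positive and extends by zero to a closed positive current on $X$. Its class $\Gamma$ has the following properties.

1. $\Gamma\cdot\beta\ge0$ for every pseudoeffective class $\beta$.
2. Only finitely many prime divisors $E_1,\dots,E_r$ satisfy $\Gamma\cdot E_i=0$. Their classes are linearly independent, and they generate the cone of pseudoeffective classes $\beta$ with $\Gamma\cdot\beta=0$.
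3. $\Gamma\cdot D_T=0$.
4. If $\alpha$ is semistable, then $\Gamma=c\alpha^{n-1}-\sum_{j<n}c_j\binom{n-1}j\chi^j\alpha^{n-1-j}$.

Xiao's theorem is the stable case of Theorem C for $F=\sigma_{n-1}+c_n\sigma_n$, with $c_n\ge0$ chosen so that $c=1$. For the inverse $\sigma_{n-1}$ equation, no blow-ups are needed to compute $\zeta$.

**Corollary D.** If $F=\sigma_{n-1}$, then
$$\zeta=\min_D\frac{n\,\chi^{n-1}\cdot(\alpha-D)}{\operatorname{vol}(\alpha-D)},$$
where $D$ ranges over effective $\mathbb R$-divisors on $X$ with $\alpha-D$ big. The minimum is attained at $D_T$, and $D_T\ne0$ exactly when $\alpha$ is unstable.

The main novelty is the unstable case for every $F$ not proportional to $\sigma_1$, in particular for $\sigma_k$ with $2\le k\le n-1$. For the $J$-flow, Theorems A and B recover results of [L] and [F]. The Fang–Ma theorem is used only for B(2), B(3) and their consequences.

### Method and credit

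For $k\ge2$, a bound on $F$ gives no lower bound on the metric, and $F$ is not linear in $A^{-1}$. Our proof uses neither mass concentration nor the cone-preserving Bergman regularization of [L]. Instead, a conservation law for the flow gives a rigidity theorem (Proposition 5). Applied to $F$, it yields uniqueness. Applied to $F-\varepsilon\sigma_n$, it yields a strict subsolution, which we never need to regularize.

The analytic threshold, the deduction of uniqueness from rigidity, and the plan of estimating the flow against a singular subsolution follow Liu [L]. A small negative $\sigma_n$ term appears in [C, DP, FM]. The trace estimate goes back to [SW, FLM], and the use of the Alexandrov maximum principle follows [Sz]. The passage from $L^p$ to pointwise Laplacian bounds is in the spirit of [BD]. The use of energies of envelopes is inspired by [BB].

### Standard tools

Write $\bar u$ for the $\chi^n$-mean of $u$. Closed positive currents in $\alpha$ form a weakly compact set, and $\omega_0$-psh functions satisfy
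$$\sup u\le\bar u+C,\qquad\|u-\bar u\|_{L^1}\le C. \tag{2}$$

We use the Krylov–Tso maximum principle [Ts] on a cylinder in $\mathbb C^n\times\mathbb R$ of radius and height at most $1$. Let $L=L^{i\bar j}\partial_i\partial_{\bar j}$ have smallest eigenvalue $\ell(x,t)>0$. If $(\partial_t-L)u\le f$, and $u\le0$ on the parabolic boundary, then
$$\sup u\le C_n\Big(\int f_+^{2n+1}\ell^{-2n}\Big)^{1/(2n+1)}. \tag{3}$$

Finally, for the concave parabolic equations below, local bounds on the potential and two-sided bounds on $\omega_t$ give interior bounds on all derivatives. This is the parabolic Evans–Krylov theorem in complex form [Ch], followed by Schauder estimates.

## 2. Two convex operators and their flows

For nonempty $I\subset\{1,\dots,n\}$ write $\mu_I=\prod_{i\in I}\mu_i$ and $c_I=c_{|I|}$, so that $F=\sum_Ic_I\mu_I$. Let $F_\infty(A)$ be obtained from $F(A)$ by replacing $\mu_n$ with $0$.

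For each $M>0$ there is $b>0$ such that, on $\{F\le M\}$,
$$\text{every index }i\text{ lies in a set }I\text{ with }|I|=k\text{ and }c_k\mu_I\ge b\sigma_n. \tag{4}$$
Indeed, take $I=\{1,\dots,k\}$ if $i\le k$, and $I=\{1,\dots,k-1,i\}$ otherwise. Every $j\notin I$ has $\mu_j\le\mu_k\le(M/c_k)^{1/k}$.

Fix $M>2\max F(\omega_0)$ and the corresponding $b$. Define
$$G=F-\frac b{2n}\sigma_n\quad\text{on }\{F\le M\},\qquad G=+\infty\quad\text{elsewhere}.$$
By (4), on $\{F\le M\}$ we have
$$F/2\le G<F,\qquad F_\infty\le G. \tag{5}$$

Let $H$ denote either $h\circ F$ or $G$, where $h(+\infty)=+\infty$. At a diagonal $A$, its linearization has the form
$$L(\eta):=-DH_A(\eta)=\sum_i a_i\mu_i\eta_{i\bar i}.$$

**Lemma 1.** The function $H$ is convex, nonincreasing and lower semicontinuous on Hermitian forms. Where $H$ is finite and $F$ lies in a fixed compact subset of $(0,\infty)$, we have $C^{-1}\sigma_n\le a_i\le C$. Where $H$ is finite, every complex matrix $\eta$ and every index $p$ satisfy
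$$D^2H_A(\eta,\eta^*)\ge\sum_i a_i\mu_i\mu_p|\eta_{i\bar p}|^2. \tag{6}$$

*Proof.* We have $F=\sum_Ic_I\det((A^{-1})_{I\times I})$. Put $x_i=\mu_i\eta_{i\bar i}$ and $x_I=\sum_{i\in I}x_i$. Expanding the minors to second order gives $a_i=\sum_{I\ni i}c_I\mu_I$ when $H=F$, and
$$D^2F(\eta,\eta^*)=\sum_Ic_I\mu_I|x_I|^2+\sum_ia_i|x_i|^2+\sum_{i\ne j}b_{ij}\mu_i\mu_j|\eta_{i\bar j}|^2, \tag{7}$$
where $b_{ij}=\sum_{I\cap\{i,j\}\ne\emptyset}c_I\mu_I\ge a_i$.

For $h\circ F$, the $a_i$ are multiplied by $h'(F)$, and their bounds follow from (4). We have $h''(F)\ge-h'(F)/F$. Also $|DF(\eta)|^2\le F\sum_I c_I\mu_I|x_I|^2$ by Cauchy–Schwarz. So the first sum in (7) absorbs the $h''$ term, which gives (6).

For $G$, formula (7) holds with $c_n$ replaced by $c_n-b/2n$. We still have $b_{ij}\ge a_i$, and (4) gives $a_i\ge b\sigma_n/2$. Choose $I\ni p$ as in (4). The only negative contribution has size at most
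$$\frac b{2n}\sigma_n\Big|\sum_i x_i\Big|^2\le\frac b2\sigma_n\Big(|x_I|^2+\sum_{i\notin I}|x_i|^2\Big).$$
This is absorbed without using the term $a_p|x_p|^2$, so (6) holds.

Monotonicity and convexity follow. Since $F\to\infty$ at degenerate semipositive forms, $\{F\le M\}$ is closed. It is also convex and stable under adding semipositive forms. The extensions by $+\infty$ therefore have the stated properties. ∎

Consider the flow $\partial_t\varphi=-H(\omega_t)$ with $\varphi_0=0$. From now on $L$ is the linearization at $\omega_t$, and $Lu$ means $L(dd^cu)$. Put $w=\operatorname{tr}_\chi\omega_t$.

**Lemma 2.** The flow exists for all time. Uniformly in $t$, we have $|\partial_t\varphi|\le C$, $C^{-1}\le F(\omega_t)\le C$, and
$$\omega_t^n\ge C^{-1}\chi^n,\qquad w\ge C^{-1},\qquad \mu_i\le Cw^n,\qquad C^{-1}w^{-n-1}\le a_i\mu_i\le Cw^n. \tag{8}$$
There is a constant $C_0$, depending only on $\chi$, such that
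$$(\partial_t-L)w\le C_0wL(\chi)-\frac{|\partial w|_L^2}w,\qquad\text{equivalently}\qquad(\partial_t-L)\log w\le C_0L(\chi). \tag{9}$$

*Proof.* Since $(\partial_t-L)H(\omega_t)=0$, the function $H(\omega_t)$ stays in its initial range. This bounds $\partial_t\varphi$ and $F$. When $H=G$, (5) gives $F(\omega_t)\le2\max F(\omega_0)<M$.

Maclaurin's inequality bounds $\sigma_n$ above, which gives the first two bounds in (8). The other two follow from $\mu_i\ge1/w$, $\mu_1\cdots\mu_k\le C$ and Lemma 1.

Work in a $\chi$-unitary frame diagonalizing $\omega_t$. Differentiating the equation twice and commuting covariant derivatives gives
$$(\partial_t-L)w\le C_0wL(\chi)-\sum_pD^2H(\nabla_p\omega,\nabla_{\bar p}\omega).$$
Since $\omega$ is closed, $\nabla_p\omega_{i\bar p}=\nabla_i\omega_{p\bar p}$. Also $|\nabla_iw|^2\le w\sum_p\mu_p|\nabla_i\omega_{p\bar p}|^2$. So (6) gives (9).

Choose $K$ with $K\omega_0\ge C_0\chi$. Since $L(\omega_t)=\sum a_i\le C$, we get $(\partial_t-L)(\log w-K\varphi)\le C$. Thus $w$ is bounded on finite time intervals. By (8) and the higher-order estimates, the flow continues for all time. ∎

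## 3. Rigidity and barriers

**Lemma 3.**

(a) Suppose closed positive currents $S_j$ converge weakly to $S$, that $H(S_{j,ac})\le f_j$ a.e., and that $f_j$ converges in $L^1$ to a constant $e$. Then $H(S_{ac})\le e$ a.e.

(b) Let $R_i=\theta+dd^c\rho_i$, $i=1,2$, be closed positive currents with $\theta$ smooth. Put $\rho=\log(e^{\rho_1}+e^{\rho_2})$ and $p=e^{\rho_1-\rho}$. Then
$$\theta+dd^c\rho\ge pR_{1,ac}+(1-p)R_{2,ac}+p(1-p)\,i\partial(\rho_1-\rho_2)\wedge\bar\partial(\rho_1-\rho_2).$$

(c) Let $S=\omega_0+dd^c\psi\ge0$. Suppose $L(S_{ac})\ge f$ a.e., where $L$ is positive definite and $L,f$ are continuous. If $q$ is smooth and $\psi-q$ has a local maximum at $x$, then $L(\omega_0+dd^cq)\ge f$ at $x$.

*Proof.* (a) Work in a local unitary frame. By Lemma 1, $H$ is the supremum of countably many affine functions $A\mapsto e_0-\operatorname{tr}(WA)$ with $W\ge0$. For each of them, $e_0-\operatorname{tr}(WS_j)\le f_j$ as measures, because the singular part of $S_j$ is positive. Pass to the limit and take absolutely continuous parts.

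(b) For smooth potentials this is an identity. In general, mollify the local psh potentials. Their values, gradients and complex Hessians converge a.e., the last to the absolutely continuous parts. Apply Fatou's lemma.

(c) Freeze the coefficients of $L$ at $x$ to get $L_x$. Since $S\ge0$, for each $\varepsilon>0$ we have $L_x(S)\ge(1-\varepsilon)L(S)\ge(1-\varepsilon)f$ near $x$. If the conclusion failed, $L_x(\psi-q)$ would be bounded below by a positive constant near $x$. The mean value inequality for $L_x$ would then exclude a local maximum. ∎

Define $\zeta_H$ as we defined $\zeta$, with $H$ in place of $F$. By compactness and Lemma 3(a), the infima $\zeta$ and $\zeta_G$ are attained. In particular $\zeta>0$, and $\zeta_{h\circ F}=h(\zeta)$.

**Lemma 4.** For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $0\le s\le t$,
$$\bar\varphi_t-\bar\varphi_s\le-(\zeta_H-\varepsilon)(t-s)+C_\varepsilon .$$

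*Proof.* Suppose not. Since $\partial_t\varphi$ is bounded, there are intervals $[s_j,t_j]$ with $t_j-s_j\to\infty$ and
$$\frac{\bar\varphi_{s_j}-\bar\varphi_{t_j}}{t_j-s_j}\to e\le\zeta_H-\varepsilon.$$
Let $S_j$ be the average of $\omega_t$ over $[s_j,t_j]$. Jensen's inequality gives
$$H(S_j)\le\frac{\varphi_{s_j}-\varphi_{t_j}}{t_j-s_j}.$$
By (2), the right side tends to $e$ in $L^1$. By Lemma 3(a), a weak limit $S$ of the $S_j$ satisfies $H(S_{ac})\le e<\zeta_H$. This is a contradiction. ∎

**Proposition 5 (rigidity).** Let $H=F$ or $H=G$. If a closed positive current $S\in\alpha$ satisfies $H(S_{ac})\le\zeta_H$ a.e., then $H(S_{ac})=\zeta_H$ a.e.

*Proof.* The form $H(\omega)\omega^n$ is a polynomial in $\omega$ and $\chi$ with constant coefficients. Its derivative in the direction $\eta$ is $\Theta\wedge\eta$ for a closed form $\Theta$. Hence
$$L(\eta)\,\omega^n=(nH\omega^{n-1}-\Theta)\wedge\eta. \tag{10}$$
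Along the flow $\partial_t\varphi=-H$, we have $dd^c(nH\omega_t^{n-1}-\Theta)=-\partial_t(\omega_t^n)$. Integration by parts gives the conservation law
$$\frac d{dt}\int_XU\omega_t^n=\int_X(\partial_t-L)U\;\omega_t^n. \tag{11}$$
This holds, with $LU$ read as a distribution, whenever $U$ and $\partial_tU$ are bounded and continuous in $t$.

Write $S=\omega_0+dd^c\psi$ with $\psi\le0$, and put $g=\zeta_H-H(S_{ac})\ge0$. Fix $\varepsilon,\tau>0$. By Lemma 4 and (2), there is a positive number $K=\varepsilon\tau+C_\varepsilon'$ with $\varphi_t+\zeta_Ht\le K$ for $0\le t\le\tau$. Set
$$v=\psi-\varphi_t-\zeta_Ht+K,\qquad U=\log(1+e^v),\qquad p=\frac{e^v}{1+e^v}.$$
Since $v\ge\psi$, we have $p\ge e^\psi/2$.

Lemma 3(b) gives $dd^cU\ge p(S_{ac}-\omega_t)$. By convexity of $H$,
$$(\partial_t-L)U\le p\big(H(\omega_t)-L(S_{ac}-\omega_t)-\zeta_H\big)\le-pg .$$
Now integrate (11) over $[0,\tau]$. Using $U\ge0$, $U|_{t=0}\le K+1$ and (8), we obtain
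$$C^{-1}\tau\int_Xe^\psi g\,\chi^n\le(\varepsilon\tau+C_\varepsilon'+1)\,\alpha^n .$$
Divide by $\tau$, let $\tau\to\infty$, and then let $\varepsilon\to0$. It follows that $g=0$ a.e. ∎

**Proof of Theorem A(1).** Existence was noted above. Suppose $\omega_0+dd^c\psi_1$ and $\omega_0+dd^c\psi_2$ are both minimizers, and put $S=\omega_0+dd^c\log(e^{\psi_1}+e^{\psi_2})$.

The function $F$ is convex and strictly decreasing. So Lemma 3(b) gives $F(S_{ac})\le\zeta$, with strict inequality at almost every point where $\partial(\psi_1-\psi_2)\ne0$. By Proposition 5, this gradient vanishes a.e. Since $\psi_1-\psi_2\in W^{1,1}$, it is constant. ∎

Call a closed positive current $B\in\alpha$ a *barrier* if there are $\kappa,\delta,K>0$ such that, at almost every point,
$$F(B_{ac}-\kappa\chi+K\,i\xi\wedge\bar\xi)\le\zeta-\delta\quad\text{for all unit }(1,0)\text{-covectors }\xi. \tag{12}$$
Let $S\in\alpha$ be a closed positive current and let $0<s<1$. Convexity of $F$ shows:
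$$\text{if }F(S_{ac})\le\zeta+\varepsilon\text{ with }0\le\varepsilon<s\delta,\text{ then }(1-s)S+sB\text{ is a barrier.} \tag{13}$$

**Proposition 6.** There is a barrier $B$ with $F(B_{ac})$ bounded.

*Proof.* We have $F(T_{ac})\le\zeta\le\max F(\omega_0)<M$. So $G(T_{ac})<\zeta$ a.e., and $\zeta_G\le\zeta$. Equality would contradict Proposition 5 for $G$. Therefore
$$\zeta_G<\zeta .$$

Let $S$ attain $\zeta_G$. By (5), $F_\infty(S_{ac})\le\zeta_G$. Choose $\varepsilon\in(0,1)$ with $(1-\varepsilon)^{-n}\zeta_G<\zeta$, and $\kappa>0$ with $\varepsilon\omega_0\ge2\kappa\chi$. Put $B=(1-\varepsilon)S+\varepsilon\omega_0$. Since $B\ge2\kappa\chi$, the function $F(B_{ac})$ is bounded.

The form $A=B_{ac}-\kappa\chi+Ki\xi\wedge\bar\xi$ dominates $(1-\varepsilon)S_{ac}+\kappa\chi$. Its reciprocal eigenvalues satisfy $\mu_i\le1/\kappa$ and $\mu_n\le1/K$. Hence
$$F(A)\le F_\infty(A)+C_\kappa/K\le(1-\varepsilon)^{-n}\zeta_G+C_\kappa/K.$$
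Taking $K$ large gives (12). ∎

## 4. Uniform estimates

In Sections 4 and 5 we take $H=h\circ F$ and normalize $h(\zeta)=0$, so that $\zeta_H=0$.

**Proposition 7.** Let $B=\omega_0+dd^c\psi$ be any barrier, with $\psi\le0$, and put $\gamma=(C_0+1)/\kappa$. Then, uniformly in $t$,
$$\log w\le C+\gamma(\varphi_t-\bar\varphi_t-\psi).$$
In particular, by (2) and (8),
$$w\le Ce^{-\gamma\psi},\qquad\varphi_t-\bar\varphi_t\ge\psi-C. \tag{14}$$

*Proof.* **Step 1: a differential inequality.** In (12), choose $\xi$ to correspond to the largest eigenvalue of $\omega_t$. Then $L(i\xi\wedge\bar\xi)=a_n\mu_n\le C/w$. Put $\delta_1=-h(\zeta-\delta)>0$. Convexity of $H$ gives, for every $t$ and almost every $x$,
$$H(\omega_t)-L(B_{ac}-\omega_t)\le-\delta_1-\kappa L(\chi)+C/w .$$
Let $Q=\log w+\gamma(\psi-\varphi_t)$ and $\varepsilon=\gamma\delta_1/3$. By (9) and Lemma 3(c), the upper semicontinuous function $Q$ satisfies
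$$(\partial_t-L)Q\le-3\varepsilon-L(\chi)+C_1/w \tag{15}$$
in the viscosity sense. That is, (15) holds for smooth functions touching $Q$ from above in a backward neighbourhood of a point.

Fix $\tau$. Let $Q+\varepsilon t$ attain its maximum $m$ over $X\times[0,\tau]$ at $(x_0,t_0)$. We claim that
$$Q(x_0,t_0)+\gamma\bar\varphi_{t_0}\le C, \tag{16}$$
with $C$ independent of $\tau$. This is clear if $t_0\le1$, so assume $t_0>1$.

**Step 2: a set of definite measure.** Take coordinates centred at $x_0$, from a uniform family of charts, and let $\mathcal C=\{|z|\le1\}\times[t_0-1,t_0]$. Fix a uniform $\eta\in(0,\varepsilon]$ with $\eta\,dd^c|z|^2\le\chi$. Put
$$V=Q+\varepsilon t-m+\eta\big(1-|z|^2-(t_0-t)\big).$$
Then $V\le0$ on the parabolic boundary, $V(x_0,t_0)=\eta$, and $(\partial_t-L)V\le-\varepsilon+C_1/w$ in the viscosity sense.

Let $R=C_1/\varepsilon$ and consider the compact set $E=\{V\ge0,\ w\le R\}\subset\mathcal C$. Let $C_2$ be a uniform upper bound for $C_1/w$. Choose a smooth function $0\le f\le C_2$ that equals $C_2$ on $E$ and is supported in a neighbourhood of $E$ where $w\le2R$. Let $q\ge0$ solve $(\partial_t-L)q=f$ with zero parabolic boundary values.

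Suppose $V-q$ had a positive maximum. At that point $V>0$ and $f\le-\varepsilon+C_1/w$. This is impossible if $w>R$, since $f\ge0$. It is also impossible if $w\le R$, since then $f=C_2$. Hence $V\le q$.

By (8), $L$ is uniformly elliptic on $\operatorname{supp}f$. So (3) gives
$$\eta\le\sup q\le C|\operatorname{supp}f|^{1/(2n+1)}.$$
Shrinking the support to $E$ yields $|E|\ge C^{-1}$.

**Step 3: conclusion.** On $E$ we have
$$Q(x_0,t_0)-\eta\le Q\le\log R-\gamma\varphi_t .$$
By (2) and the bound on $\partial_t\varphi$, we have $\int_{\mathcal C}|\varphi_t-\bar\varphi_{t_0}|\le C$. Averaging the last display over $E$ proves (16).

Finally, (16) and Lemma 4 give
$$Q(x,\tau)\le C-\gamma\bar\varphi_{t_0}-\varepsilon(\tau-t_0)\le C'-\gamma\bar\varphi_\tau .\qquad∎$$

Fix once and for all a barrier $B=\omega_0+dd^c\psi_B$ from Proposition 6. Put $n_1=(n+1)(4n+1)$ and
$$Z=\{x: e^{-n_1\gamma\psi_B}\text{ is not integrable near }x\}.$$
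Changing $\omega_0$ changes $\psi_B$ by a smooth function. So the same $Z$ serves for all $\omega_0$ and $h$.

By Nadel's coherence theorem, the holomorphic germs $g$ with $|g|^2e^{-n_1\gamma\psi_B}$ integrable form a nonzero coherent ideal sheaf. Its zero set is $Z$, which is therefore a proper analytic set. The Łojasiewicz inequality for local generators gives $N_0$ with
$$\int_Xd^{N_0}e^{-n_1\gamma\psi_B}\chi^n<\infty. \tag{17}$$

**Proposition 8.** There are $C,N$ such that $C^{-1}d^N\chi\le\omega_t\le Cd^{-N}\chi$ on $X\setminus Z$ for all $t$.

*Proof.* It suffices to consider $x\notin Z$ and $t\ge1$. Take a coordinate ball $\mathbb B$ about $x$ whose radius $r$ is a small fixed multiple of $d(x)$. Choose a cutoff $0\le\rho\le1$ on $\mathbb B\times[t-1,t]$ that vanishes on the parabolic boundary and satisfies
$$\rho(x,t)=1,\qquad |\partial_t\rho|+|\partial\rho|^2+|dd^c\rho|\le Cr^{-2}.$$
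When we compute $(\partial_t-L)(\rho^2w)$, the gradient term in (9) absorbs the cross term. With (8), this gives
$$(\partial_t-L)(\rho^2w)\le Cr^{-2}w\,(1+L(\chi))\le Cr^{-2}w^{n+1}.$$
Now (3), (8) and (14) imply
$$w(x,t)\le Cr^{-2}\Big(\int_{\mathbb B}e^{-n_1\gamma\psi_B}\chi^n\Big)^{1/(2n+1)}.$$
By (17), the right side is at most $Cd(x)^{-N}$. The lower bound follows from $\mu_i\le Cw^n$, after increasing $N$. ∎

By (2) and Proposition 8, $\varphi_t-\bar\varphi_t$ is locally uniformly bounded on $X\setminus Z$. The higher-order estimates therefore hold on compact subsets of $X\setminus Z$, uniformly in time.

## 5. Proof of Theorem A(2) and A(3)

Let $\Omega=nF\omega^{n-1}-\Theta$ be the strictly positive form in (10) for the operator $F$. Integration by parts gives
$$\frac d{dt}\int_XF^2\omega_t^n=\int_X(2F\Theta-nF^2\omega_t^{n-1})\wedge dd^c\partial_t\varphi=-2\int_Xh'(F)\,i\partial F\wedge\bar\partial F\wedge\Omega .$$
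So the last integral is integrable over $t\in[0,\infty)$.

Let $t_j\to\infty$. After passing to a subsequence, $\omega_{t_j}$ converges weakly to a current $S$, and $\varphi_{t_j+t}-\bar\varphi_{t_j}$ converges in $C^\infty_{loc}((X\setminus Z)\times[0,\infty))$.

The limit flow has $\partial F=0$. As $X\setminus Z$ is connected, its speed is constant in space. Its metric is therefore independent of time and equals $S$ on $X\setminus Z$. Thus $F(S_{ac})$ is a constant $c'$. By dominated convergence,
$$\bar\varphi_{t_j}-\bar\varphi_{t_j+\tau}\to h(c')\tau\qquad\text{for each }\tau>0. \tag{18}$$

We show that $c'\le\zeta$. For $0<s<1$, write $(1-s)T+sB=\omega_0+dd^c\psi_s$. This current is a barrier by (13), and its absolutely continuous part satisfies $F\le\zeta+Cs$.

Put $e_s=h(\zeta+Cs)$. Convexity and Lemma 3(c) give $(\partial_t-L)(\psi_s-\varphi_t)\le e_s$ in the viscosity sense. The maximum principle, together with (14) for $\psi_s$ at time $t_j$, yields
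$$\psi_s-\varphi_{t_j+\tau}\le C_s-\bar\varphi_{t_j}+e_s\tau .$$
Average over $X$ and use (18) to get $h(c')\tau\le C_s'+e_s\tau$. Letting $\tau\to\infty$ and then $s\to0$ gives $c'\le\zeta$.

By Theorem A(1), $S=T$ and $c'=\zeta$. Every sequence $t_j\to\infty$ thus has a subsequence along which $\omega_{t_j}\to T$, weakly on $X$ and locally smoothly off $Z$. Together with Proposition 8, this proves Theorem A. ∎

## 6. Proof of Theorem B

### Every admissible class satisfies $\zeta P^n\le\Lambda(P)$

On $Y$ there is a Kähler class $\pi^*\alpha-\{E\}$ with $E$ effective. Taking convex combinations with it, we may assume that $P=\pi^*\alpha-\{D\}$ contains a Kähler form $\theta$.

Write $\theta+[D]=\pi^*\omega_0+dd^c\rho$. Run the flow $\partial_t\varphi=-F$ and put $f_t=\pi^*\varphi_t-\rho$. This function tends to $+\infty$ along $D$. Off $D$, it is smooth and $\theta+dd^cf_t=\pi^*\omega_t$.

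Let $v_t$ be the largest $\theta$-psh function below $f_t$. The competitors are uniformly bounded above. So we may smoothly truncate $f_t$ at a high level without changing $v_t$ or the contact set $K_t=\{v_t=f_t\}$.

The envelope of a smooth function in a Kähler class is $C^{1,1}$ [To], and its Monge–Ampère measure is carried by the contact set. Thus $\nu_t=(\theta+dd^cv_t)^n$ is carried by $K_t$, and $\theta+dd^cv_t=\pi^*\omega_t$ a.e. on $K_t$. Consequently
$$\int_Y\pi^*F(\omega_t)\,d\nu_t=\int_{K_t}\Lambda(\theta+dd^cv_t)\le\Lambda(P).$$

Let $\mathcal E$ be the Monge–Ampère energy, the primitive of $v\mapsto(\theta+dd^cv)^n$. It is increasing and concave, and $\mathcal E(v+a)=\mathcal E(v)+aP^n$ for constants $a$. For $0\le s<t\le\tau$,
$$\mathcal E(v_t)-\mathcal E(v_s)\ge\int(v_t-v_s)\,d\nu_t\ge\int\pi^*(\varphi_t-\varphi_s)\,d\nu_t\ge-(t-s)\Lambda(P)-C_\tau(t-s)^2 .$$
Summing over finer and finer partitions gives $\mathcal E(v_\tau)\ge\mathcal E(v_0)-\tau\Lambda(P)$.

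On the other hand, Lemma 4 and (2) give $v_\tau\le v_0-(\zeta-\varepsilon)\tau+C_\varepsilon$. Letting $\tau\to\infty$ and then $\varepsilon\to0$ proves $\zeta P^n\le\Lambda(P)$.

### Approximating $T$ by admissible classes

**Lemma 9.** There are admissible classes $P_m$, on modifications $\pi_m$, such that for all $j$ and all Kähler forms $\eta_i$ on $X$,
$$P_m^j\cdot\pi_m^*(\eta_1\cdots\eta_{n-j})\to\int_{X\setminus Z}T^j\wedge\eta_1\wedge\dots\wedge\eta_{n-j}. \tag{19}$$
If all Lelong numbers of $T$ vanish, one can take $P_m=\alpha$.

*Proof.* Write $T=\omega_0+dd^c\psi$. Demailly's approximation [D, §3] gives, along a sequence $m\to\infty$, functions $\psi_m\ge\psi-C_m$ and numbers $\varepsilon_m\to0$ with two properties:

* $R_m=(1+\varepsilon_m)\omega_0+dd^c\psi_m\ge0$.
* Locally $\psi_m=\frac1m\log\sum|g_i|^2+O(1)$, where the $g_i$ generate the ideal $\mathcal I_m$ of germs $g$ with $|g|^2e^{-m\psi}$ integrable.

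We have $\psi\in L^1$ and $|\Delta\psi|\le Cd^{-N}$ off $Z$. Interior elliptic estimates give $|\nabla\psi|\le Cd^{-N_1}$ for some $N_1\ge1$. So $\psi$ oscillates by at most $1$ on the ball about $x$ of radius $r=C^{-1}d(x)^{N_1}$. The mean value inequality gives $|g_i(x)|^2\le C_mr^{-2n}e^{m\psi(x)}$. Hence
$$\psi_m\le\psi+\frac{2nN_1}m|\log d|+C_m .$$

Choose an $\omega_0$-psh function $\rho_Z$ that is smooth off $Z$ and has logarithmic poles along $Z$, so that $\rho_Z\le C^{-1}\log d+C$. After enlarging $\varepsilon_m$, still with $\varepsilon_m\to0$, we have
$$\psi_m+\varepsilon_m\rho_Z-C_m\le\psi\le\psi_m+C_m .$$

For a closed positive current $R$ with potentials locally bounded off $Z$, put $\mathcal M(R)=\int_{X\setminus Z}R^j\wedge\eta_1\wedge\dots\wedge\eta_{n-j}$. This mass is finite. Within a cohomology class, it does not decrease when $R$ becomes less singular [BEGZ, Theorem 1.16]. Therefore
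$$\mathcal M(T+\varepsilon_m\omega_0)\le\mathcal M(R_m)\le\mathcal M\big(R_m+\varepsilon_m(\omega_0+dd^c\rho_Z)\big)\le\mathcal M(T+2\varepsilon_m\omega_0).$$
It follows that $\mathcal M(R_m)\to\mathcal M(T)$.

Let $\pi_m$ principalize $\mathcal I_m$. Then $\pi_m^*R_m=(1+\varepsilon_m)(R_m'+[D_m])$, where $D_m\ge0$ and $R_m'\ge0$ has bounded local potentials. The class $P_m=\{R_m'\}=\pi_m^*\alpha-\{D_m\}$ is nef. The left side of (19) equals $(1+\varepsilon_m)^{-j}\mathcal M(R_m)$, which proves (19). In particular $P_m^n>0$ for large $m$.

If all Lelong numbers vanish, then $\mathcal I_m=\mathcal O_X$ by Skoda's integrability theorem, so $P_m=\alpha$. ∎

Since $\Lambda(T)=\zeta T^n$ off $Z$, Lemma 9 gives $\Lambda(P_m)/P_m^n\to\zeta$. This proves B(1).

### Stability and semistability

A Kähler solution of $F(\omega)=c$ is stationary for the flow. By Theorem A it equals $T$, and then $\zeta=c$. Conversely, if $T$ is a Kähler form on $X$, it is such a solution. So B(2) follows from the Fang–Ma theorem.

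We prove B(3) by a cycle of implications.

*Vanishing Lelong numbers imply $\zeta=c$.* This follows from Lemma 9 with $P_m=\alpha$.

*The equality $\zeta=c$ implies semistability.* Let $V$ have codimension $q$. Let $\pi$ principalize its ideal, with resulting divisor $E$. Then $P=\pi^*\alpha-\varepsilon\{E\}$ is admissible for small $\varepsilon>0$. We have $\pi_*((-E)^i)=0$ for $0<i<q$, and $\pi_*((-E)^q)=-[V]$. Using $\binom nj\binom{n-j}q=\binom nq\binom{n-q}j$, we get
$$0\le\Lambda(P)-cP^n=\binom nq\varepsilon^qJ(V)+O(\varepsilon^{q+1}).$$
So $J(V)\ge0$.

*Semistability implies vanishing Lelong numbers.* Increase $c_n$ by $\varepsilon\alpha^n/\int_X\chi^n$. This replaces $c$ by $c+\varepsilon$ and makes $\alpha$ stable. By Fang–Ma, the new equation has a Kähler solution $\omega^\varepsilon$, and $F(\omega^\varepsilon)\le c+\varepsilon$.

The threshold of the new operator is $c+\varepsilon$. By B(1) for that operator, $(c+\varepsilon)P^n\le\Lambda(P)+\varepsilon\alpha^n$ for all admissible $P$. Letting $\varepsilon\to0$ shows that $\zeta=c$.

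Now fix $s\in(0,1)$ and take $\varepsilon<s\delta$. By (13), $(1-s)\omega^\varepsilon+sB$ is a barrier. Letting $t\to\infty$ in (14), we find that the potential of $T$ is at least $s\psi_B-C_s$. So the Lelong numbers of $T$ are at most $s$ times those of $B$. Let $s\to0$. ∎

## 7. Proofs of Theorem C and Corollary D

**Proof of Theorem C.** The form $n\Omega_T$ is the form in (10) for $H=F$ at $T$, so it is strictly positive. The extensions by zero of the forms $T^j|_{X\setminus Z}$ are the non-pluripolar powers of $T$. These are closed and have finite mass [BEGZ, §1]. So $\Omega_T$ extends to a closed positive current with $L^1$ coefficients.

We claim that every closed positive $(1,1)$-current $R$ satisfies
$$\Gamma\cdot\{R\}\ge\int_{X\setminus Z}\Omega_T\wedge R. \tag{20}$$
By the main theorem of [D], there are smooth closed forms $R_j\in\{R\}$ converging weakly to $R$, with $R_j\ge-e_j\chi$. The functions $e_j\ge0$ are continuous and uniformly bounded. They tend to zero wherever the Lelong number of $R$ vanishes, hence a.e.

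For a cutoff $0\le f\le1$ with compact support in $X\setminus Z$,
$$\int f\,\Omega_T\wedge R_j\le\int\Omega_T\wedge(R_j+e_j\chi)=\Gamma\cdot\{R\}+o(1).$$
Let $j\to\infty$ and then $f\uparrow1$. This proves (20), and with it (1).

Suppose $\beta$ is pseudoeffective and $\Gamma\cdot\beta=0$. By (20), every positive current in $\beta$ is supported on $Z$. By the support theorem, it is an effective combination of divisorial components of $Z$. By (1), only components with $\Gamma\cdot E=0$ occur. This gives the finiteness and generation statements in (2).

Apply Lemma 3(b) to two positive currents in such a class $\beta$. The resulting current also lies in $\beta$, so its absolutely continuous part vanishes. The two potentials therefore differ by a constant. Thus $\beta$ contains only one positive current, which forces the classes of the $E_i$ to be linearly independent. This proves (2).

For (3), put $T_s=(1-s)T+s\omega_0$ with $0\le s\le1$. The classes $(1-s)P_m+s\pi_m^*\alpha$ are admissible. By B(1) and (19),
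$$\int_{X\setminus Z}\big(\zeta T_s^n-\Lambda(T_s)\big)\le0,$$
with equality at $s=0$. Differentiate at $s=0$ and apply (20) to $T-[D_T]$:
$$\Gamma\cdot\alpha\le\int_{X\setminus Z}\Omega_T\wedge T\le\Gamma\cdot(\alpha-D_T).$$
Together with (1), this gives $\Gamma\cdot D_T=0$.

If $\alpha$ is semistable, then $\zeta=c$ and (19) holds with $P_m=\alpha$. Since Kähler classes span $H^{1,1}(X,\mathbb R)$, statement (4) follows by duality. ∎

**Proof of Corollary D.** We use two facts from [B]. The volume of a pseudoeffective class is the supremum of $\int S_{ac}^n$ over its positive currents, and it is positive exactly when the class is big. The volume of a big class $\beta$ is also the supremum of $P^n$ over Kähler classes $P=\pi^*\beta-\{D'\}$ with $D'\ge0$.

For $\beta=\alpha-D$, such classes $P$ are admissible. So
$$\zeta P^n\le n\,\pi^*\chi^{n-1}\cdot P\le n\chi^{n-1}\cdot(\alpha-D).$$
Hence $\zeta\operatorname{vol}(\alpha-D)\le n\chi^{n-1}\cdot(\alpha-D)$.

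For $D=D_T$ the reverse inequality holds:
$$\zeta\operatorname{vol}(\alpha-D_T)\ge\zeta\int_{X\setminus Z}T^n=n\int_{X\setminus Z}\chi^{n-1}\wedge T=n\chi^{n-1}\cdot(\alpha-D_T)>0.$$
This proves the formula, with the minimum attained at $D_T$.

If $D_T=0$, the formula gives $\zeta=c$, so $\alpha$ is semistable. If $\alpha$ is semistable, then $T$ has zero Lelong numbers, so $D_T=0$. ∎
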